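\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\eps{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\jv}{\langle v\rangle}

\begin{document}

\title{Filamentation near Maxwellian data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\subsubsection*{Abstract}

We prove that every small $x$-dependent perturbation of a Maxwellian, or of a more general single-humped equilibrium, filaments forever under the Vlasov-Poisson flow on $\TT\times\RR$. Weighted $L^2$ norms of $\partial_v^2 f$ grow at least like $t^2$ on average, which is the rate of free transport, and at least like $t^{2-\eta}$ at all times. Four derivatives of the data suffice, and no genericity is assumed. The same growth holds for arbitrarily large rearrangements of an equilibrium, stable or not, unless they have its energy and momentum. The proof rests on an exact virial identity for the level curves of $f$.

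%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%

Two mechanisms compete in a periodic collisionless plasma.

\begin{itemize}
\item {\em Phase mixing.} Particles with different velocities drift apart. A free wave $g(x-vt,v)$ that depends on $x$ is drawn into thin filaments, and its second derivative in $v$ reaches the size $t^2$. This is the cause of Landau damping.

\item {\em Echoes and trapping.} The self-consistent field can act against the drift. It can bring filaments back into focus \cite{Gould}. It can also hold particles in a potential well, as in the BGK waves \cite{BGK}, which never mix.
\end{itemize}

For small analytic or Gevrey data, phase mixing prevails. This is the theorem of Mouhot and Villani \cite{MV}, refined in \cite{BMM,GNR1,IPWW}. At finite regularity the perturbative method breaks down, because chains of echoes amplify high frequencies without bound \cite{Bedrossian,Luo}. Grenier, Nguyen, and Rodnianski \cite{GNR2} constructed special solutions outside the classes of \cite{MV,BMM} that still mix and damp. One would like to know what happens to {\em all} small data of finite regularity, and first of all whether the field can bring phase mixing to a halt.

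The closest results are of two kinds. Lin and Zeng \cite{Lin} found BGK waves in every $W^{s,p}$ neighborhood of an equilibrium when $s<1+1/p$. They also proved that a solution which stays {\em for all times} in a small $L^2_xH^s_v$ neighborhood of a stable equilibrium, $s>3/2$, has no electric field. This says nothing about a solution that has left the neighborhood. On the other hand, Drivas, Elgindi, and Jeong \cite{DEJ} derived gradient growth for planar fluids from the stability of twisting, and Tae \cite{Tae} applied their method to the Vlasov-Poisson system; see also \cite{AS} for the Euler equations. These growth results concern generic or suitably prepared data.

In this paper we show that near a single-humped equilibrium there are no exceptions. Whatever echoes or trapping occur, filamentation continues on average at the full rate of free transport.

Precisely, let $\TT=\RR/2\pi\ZZ$ and consider
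\begin{equation}\label{VP}
\partial_t f+v\partial_x f+E\partial_v f=0,\qquad E=-\partial_x\phi,\qquad \partial_xE=\rho-\bar\rho,
\end{equation}
where $\rho=\int f\,dv$, $\bar\rho$ is its mean, and $\phi$ has mean zero. The energy and the momentum are
$$
\cE(f)=\frac12\iint v^2f\,dxdv+\frac12\|E\|_{L^2}^2,\qquad \cP(f)=\iint vf\,dxdv .
$$
The equilibrium $\mu(v)$ is subject to the following conditions.
\begin{itemize}
\item $\mu$ is positive, integrable and of class $C^4$, and $\mu'$ is bounded.
\item The critical points of $\mu$ are nondegenerate, and $|\mu'|\ge\mu/C$ for large $|v|$.
\end{itemize}
We call $\mu$ {\em single-humped} if its only critical point is $v=0$. It need not be even. Filamentation will be measured by
$$
\cN_j(t)=1+\|\jv^j\partial_v^2f(t)\|_{L^2(\TT\times\RR)}\in[1,\infty],\qquad \jv=\sqrt{1+v^2}.
$$
We say that a solution {\em filaments} if there are constants $C,C_k$ such that, for all $T>0$ and all integers $k\ge2$,
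\begin{equation}\label{fil}
\int_{|t|\ge T}\frac{dt}{\cN_1(t)}\le\frac CT,
\qquad\qquad
\cN_{2k+1}(\pm T)\ge C_k^{-1}\,T^{2-\frac{2}{k+1}} .
\end{equation}
The first bound implies that the mean of $\cN_1$ over $[T,2T]$ is at least $T^2/C$. It also implies that $\cN_1\ge\eta T^2$ outside a fraction $C\eta$ of this interval. Our main result is the following.

\begin{theorem}\label{theo-small}
Let $\mu$ be single-humped. There is $\eps_0>0$ with the following property. Let $f_0=\mu+f^0$, where $f^0\in C^4(\TT\times\RR)$ and
\begin{equation}\label{small}
\|f^0\|_{C^4(\TT\times[-1,1])}+\sup_{x,\,|v|\ge1}\Big(\frac{|f^0|}{\mu}+\frac{|\partial_vf^0|}{|\mu'|}\Big)\le\eps_0 .
\end{equation}
Then either $f_0$ is independent of $x$, or the solution of \eqref{VP} with data $f_0$ filaments.
\end{theorem}

For the Maxwellian, \eqref{small} holds whenever $f_0=\mu(1+g)$ with $g$ small in $C^4$. The rate $t^2$ cannot be improved, since it is the rate of the scattering solutions of \cite{MV,BMM}. It follows that, apart from homogeneous equilibria, no solution that passes through the ball \eqref{small} keeps $\cN_5$ bounded, even along one sequence of times tending to infinity. Thus no smooth, rapidly decaying traveling wave, and no periodic, quasi-periodic or homoclinic orbit of such functions, meets the ball, however large it may be at other times.

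Smallness is needed only to handle the closed level curves near the maximum of $f_0$. We call $f_0=\mu\circ\Psi^{-1}$ a {\em rearrangement} of $\mu$ if $\Psi$ is a $C^1$ diffeomorphism of $\TT\times\RR$ with $D\Psi$ bounded and $\det D\Psi=1$, which maps each circle $\{v=c\}$ to a curve of degree one in $x$ with $\oint v\,dx=2\pi c$. Any state prepared from $\mu$ by a smooth external potential acting for a finite time is of this form.

\begin{theorem}\label{theo-large}
Let $\mu$ have any number of humps, and let $f_0$ be a rearrangement of $\mu$ of any size. If $\cE(f_0)\ne\cE(\mu)$ or $\cP(f_0)\ne\cP(\mu)$, then the solution with data $f_0$ filaments. In particular, if $\mu$ is even and single-humped, every rearrangement other than $\mu$ filaments.
\end{theorem}

Theorem \ref{theo-large} requires no Penrose condition. We stress that neither theorem asserts the decay of the electric field. That question is not settled here, and the method is one-dimensional.

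The main tool is Proposition \ref{prop-virial}. It is a relative of Hopf's rigidity argument, which was adapted to Newton's equations in \cite{BP} and to shock formation in \cite{Bialy}. Those arguments apply until a curve folds, whereas our identity keeps its sign afterwards. The functional is of Calabi type, and its upper bound uses a topological cancellation on the universal cover, in the spirit of \cite{DEJ}. In Section \ref{sec-island} we use the classical fact that orbits of a twist system always cross in the same direction \cite{Angenent}, and we average over pairs of orbits as in \cite{GG}.

%%%%%%%%%%%%%%%%%%%%
\section{Transport of a loop}
%%%%%%%%%%%%%%%%%%%%

All our data are $C^1$, positive, and exponentially decaying in $v$. By the classical one-dimensional theory, there is a unique global solution $f(t)=f_0\circ\Phi_t^{-1}$, where $\Phi_t$ is the flow of $\dot X=V$, $\dot V=E(t,X)$. We have
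\begin{equation}\label{Ebd}
\|E\|_{L^\infty}\le\|\rho-\bar\rho\|_{L^1}\le2\|f_0\|_{L^1}.
\end{equation}
The density is continuous, $\Phi_t$ is a $C^1$ diffeomorphism with Jacobian one, and $\cE$ and $\cP$ are conserved. We also write $\Phi_t$ for the lift of the flow to $\RR^2$. The change $(t,v)\mapsto(-t,-v)$ preserves our hypotheses, so we only consider $t\ge0$.

A {\em loop} is an injective $C^1$ map $\gamma=(X,V):\RR\to\RR^2$ with $\gamma'\neq0$ and $\gamma(\theta+2\pi)=\gamma(\theta)+(2\pi,0)$. It projects to a simple closed curve on $\TT\times\RR$, and we let $\Omega$ be the region below this curve. With $\oint$ denoting the integral over one period, we define the circulation $c=\frac1{2\pi}\oint V\,dX$, the function $R=1_\Omega-1_{\{v<c\}}$, and
$$
e=\oint(V-c)^2dX,\qquad s=\oint(V-c)^2d\theta,\qquad q=\oint(X-\theta)(V-c)\,dX .
$$

For almost every $x$, the line $\{x\}\times\RR\subset\RR^2$ meets the loop transversally, at finitely many points $\gamma(\theta_i)=(x,v_i)$ with $v_1<\dots<v_n$. Going up the line, one alternately leaves and enters $\Omega$. Hence $X'(\theta_i)$ has the sign $\eps_i=(-1)^{i-1}$. For continuous periodic $g$, the area formula gives
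\begin{equation}\label{area}
\oint g\,dX=\int_0^{2\pi}\sum_i\eps_ig(\theta_i)\,dx,\qquad \oint g\,|dX|=\int_0^{2\pi}\sum_i g(\theta_i)\,dx .
\end{equation}
In particular, $\oint H(V)\,dX=\iint H'(v)R\,dxdv$ if $H\in C^1$ and $H(c)=0$. Since $R$ has the sign of $v-c$,
$$
\oint|V-c|^kdX=k\iint|v-c|^{k-1}|R|\,dxdv,\qquad k\ge2.
$$
For a given value of $\|R\|_{L^1}$, the right side is smallest when $|R|$ is the indicator of a strip centered at $v=c$. Therefore
\begin{equation}\label{bath}
\|R\|_{L^1}^2\le4\pi e,\qquad\qquad \|R\|_{L^1}^k\le C_k\oint|V-c|^kdX .
\end{equation}
Thus $e\ge0$, no matter how the loop is folded.

\begin{proposition}\label{prop-virial}
If a loop is transported by $\Phi_t$, then $c$ is constant and
\begin{equation}\label{virial}
\frac{dq}{dt}=\frac12e+\frac12s-\oint\phi(t,X)\,d\theta .
\end{equation}
\end{proposition}

\begin{proof}
First, $\frac d{dt}\oint V\,dX=\oint E\,dX+\oint V\,dV=0$. The function $\xi=X-\theta$ is periodic, and
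$$
\frac{dq}{dt}=\oint V(V-c)\,dX+\oint\xi E\,dX+\oint\xi(V-c)\,dV .
$$
The first term equals $e$, because $\oint(V-c)\,dX=0$. In the other two we integrate by parts and use $d\xi=dX-d\theta$. As $\phi$ has mean zero, $\oint\phi\,dX=0$, so that
$$
\oint\xi E\,dX=\oint\phi\,d\xi=-\oint\phi\,d\theta,
\qquad
\oint\xi(V-c)\,dV=-\frac12\oint(V-c)^2d\xi=\frac{s-e}2 .
$$
Adding the three terms gives \eqref{virial}.
\end{proof}

A direct estimate of $q$ would be quadratic in the length of the loop. Since the loop is embedded, there is a linear one.

\begin{lemma}\label{lem-geo}
Every loop satisfies
$$
|q|\le\Big(2\pi+\oint|dX|\Big)\|R\|_{L^1}+2\pi\oint|V-c|\,|dX| .
$$
\end{lemma}

\begin{proof}
Adding a constant to $\xi=X-\theta$ does not change $q$. We may thus assume that $\xi(0)=0$, so that $|\xi|\le2\pi+\oint|dX|$. Fix $x$ as in \eqref{area}.

We claim that $|\theta_{i+1}-\theta_i|<2\pi$. The loop divides $\RR^2$ into two components, each invariant under the translation by $(2\pi,0)$. The vertical segment from $\gamma(\theta_i)$ to $\gamma(\theta_{i+1})$ is a cross-cut of one of them. Its translate is a disjoint cross-cut of the same component, with endpoints $\gamma(\theta_i+2\pi)$ and $\gamma(\theta_{i+1}+2\pi)$. If $|\theta_{i+1}-\theta_i|>2\pi$, the two pairs of endpoints interlace on the boundary, which contradicts the Jordan curve theorem. Equality is excluded because $X(\theta_i)=X(\theta_{i+1})$. This proves the claim.

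Set $\xi_i=\xi(\theta_i)$ and $\xi_0=\xi_1$. By the claim, $|\xi_i-\xi_{i-1}|<2\pi$. Let $\zeta(v)=\xi_i$ for $v_i\le v<v_{i+1}$, with $v_0=-\infty$ and $v_{n+1}=+\infty$. The function $(v-c)\zeta R$ is piecewise affine with compact support, so its jumps and the integral of its derivative add up to zero. As $1_\Omega$ jumps by $-\eps_i$ at $v_i$, this reads
$$
\sum_i\eps_i\xi_i(v_i-c)=\int\zeta R\,dv+\sum_i(\xi_i-\xi_{i-1})(v_i-c)R(x,v_i^-).
$$
The right side is bounded by $\sup|\xi|\int|R|\,dv+2\pi\sum_i|v_i-c|$. We conclude by integrating in $x$ and using \eqref{area}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%
\section{Filamentation}
%%%%%%%%%%%%%%%%%%%%

\subsection{Setup}\label{sec-setup}

We shall apply \eqref{virial} to the level curves of $f$, labeled by their circulation. We say that $f_0$ is {\em layered} if we are given the following objects.

\begin{itemize}
\item A set of labels $\cO$, equal to $\RR$ or to $\RR\setminus[c^-,c^+]$ with $c^-\le c^+$, and a compact set $B\subset\TT\times\RR$, which is empty if $\cO=\RR$. We call $B$ the band.

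\item A function $\psi_0$ that equals $c^-$ on $B$. Outside $B$, it is $C^1$ with values in $\cO$, and $f_0=F(\psi_0)$. The profile $F\in C^1(\cO)$ is positive, bounded, and exponentially decaying.

\item For each $c\in\cO$, a loop $\gamma_c$ of circulation $c$ that parametrizes $\{\psi_0=c\}$, has $\Omega=\{\psi_0<c\}$, and solves $\partial_\theta(X,V)=(\partial_v\psi_0,-\partial_x\psi_0)$. On these loops, $|V-c|$ and $|q|$ are bounded uniformly in $c$.
\end{itemize}
We also require one of the following.
\begin{itemize}
\item[(I)] $B$ has measure zero and $\psi_0$ is continuous. There are finitely many $c_i\in\RR$ at which $F$ has a local extremum. Near $c_i$, the profile is strictly monotone on each side, and $|F-F(c_i)|\lesssim F'^2$. Outside any neighborhood of the $c_i$, we have $|F'|\gtrsim F$.

\item[(II)] $|F'|\gtrsim F$ on $\cO$, and $F$ is bounded below on bounded subsets of $\cO$.
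\end{itemize}
Here and below, the constants in $\lesssim$ may depend on the data and on the weight \eqref{weight}, but not on time or on the label.

Let $\psi(t)=\psi_0\circ\Phi_t^{-1}$, and let $B$ and the loops move with the flow. We write $e_c,s_c,q_c,R_c$ for the quantities attached to $\gamma_c$. Since $\Phi_t$ is symplectic, at all times we have, outside $B$,
\begin{equation}\label{coarea}
f=F(\psi),\qquad \partial_\theta X=\partial_v\psi,\qquad dx\,dv=d\theta\,dc .
\end{equation}
If $G$ is Lipschitz and compactly supported, with $G'=0$ outside $\cO$, then
\begin{equation}\label{cake}
G(\psi)-G(v)=-\int_\cO G'(c)R_c\,dc .
\end{equation}

Let $L$ be large. Set $\chi(c)=1$ for $|c|\le L$, $\chi(c)=(2-|c|/L)^2$ for $L\le|c|\le2L$, and $\chi(c)=0$ otherwise. We use the weight
\begin{equation}\label{weight}
m=(K-F)\chi+\lambda F\quad\text{on }\cO,\qquad m=0\quad\text{outside }\cO,
\end{equation}
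with $K=\max f_0$, and with $\lambda=1/2$ in case (I) and $\lambda=0$ in case (II). Note that $0\le m\lesssim F$. Define
$$
P=\int m\,e_c\,dc,\qquad S=\int m\,s_c\,dc=\iint m(\psi)(v-\psi)^2dxdv,\qquad Q=\int m\,q_c\,dc .
$$
By \eqref{Ebd}, $|V-c|\lesssim1+t$ on all the loops. Hence $e_c$, $s_c$ and, by \eqref{virial}, $q_c$ are bounded uniformly in $c$ on bounded time intervals, and $P,S,Q$ are continuous. The conservation of energy and of $\iint\psi^2f$ gives $S\lesssim1$.

The proofs of both theorems consist in checking the following criterion.

\begin{proposition}\label{prop-crit}
Let $f_0$ be layered. Assume that, for all $T\ge0$,
\begin{equation}\label{crit}
\int_0^T(1+P)\,dt\lesssim1+|Q(T)|+\|\partial_vf(T)\|_{L^2}.
\end{equation}
Then \eqref{fil} holds for positive times.
\end{proposition}

\subsection{Estimates on $Q$ from above}

\begin{lemma}\label{lem-upper}
For every integer $k\ge2$,
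$$
\|\partial_vf\|_{L^2}\lesssim\cN_1^{1/2},\qquad |Q|\lesssim\cN_1^{1/2}(1+P)^{1/2},\qquad |Q|\lesssim\cN_{2k+1}^{\frac{k+1}{2k}} .
$$
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop-crit} using Lemma \ref{lem-upper}]
Let $Y(T)$ be the left side of \eqref{crit}, so that $Y(T)\ge T$. The lemma gives $Y\lesssim\cN_1^{1/2}(Y')^{1/2}$, that is, $1/\cN_1\lesssim Y'/Y^2$. Integrating over $[T,\infty)$ yields the first bound in \eqref{fil}. The lemma also gives $T\lesssim\cN_{2k+1}(T)^{(k+1)/2k}$, which is the second.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-upper}]
We may assume that the norm on the right is finite. We first recall an inequality for square roots, of the type found in \cite{LV}. If $u\ge0$ belongs to $H^2_{loc}(\RR)$ and $j\ge1$, then
\begin{equation}\label{root}
\int_{\{u>0\}}\jv^{2j}\frac{u'^4}{u^2}\,dv\le C_j\int\big(\jv^{2j}u''^2+\jv^{2j-4}u^2\big)\,dv .
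\end{equation}
Indeed, let $u>0$, let $w\ge0$ be a compactly supported weight, and let $I=\int w^2u'^4/u^2$. An integration by parts gives
$$
I=\int\frac{3w^2u'^2u''+2ww'u'^3}{u}\le3I^{1/2}\|wu''\|_{L^2}+2I^{3/4}\Big(\int\frac{w'^4u^2}{w^2}\Big)^{1/4}.
$$
Apply this to $u+\eta$ with $w=\jv^j\beta(v/n)^2$, where $\beta$ is a smooth cutoff. Then $w'^4/w^2\le C_j\jv^{2j-4}$. Letting $\eta\to0$ and then $n\to\infty$ proves \eqref{root}.

Next, $\|\jv^{j-2}f\|_{L^2}\lesssim\cN_j$. For $j=1$ this follows from the conservation of $\|f\|_{L^2}$. For $j\ge2$ we use twice Hardy's inequality $\||v|^\alpha g\|_{L^2}\le2\||v|^{\alpha+1}g'\|_{L^2}$, valid for $\alpha\ge0$ and $g$ vanishing at infinity. Integrating \eqref{root} in $x$, we find
\begin{equation}\label{fisher}
\Big\|\jv^j\frac{|\partial_vf|^2}{f}\Big\|_{L^2}\lesssim\cN_j,
\qquad\text{hence}\qquad
\iint\jv^{2k}\frac{|\partial_vf|^2}{f}\lesssim\cN_{2k+1}\quad(k\ge0).
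\end{equation}
As $f$ is bounded, the first estimate of the lemma follows. We claim that
\begin{equation}\label{Jk}
J_k:=\iint m(\psi)\jv^{2k}|\partial_v\psi|^2\,dxdv\lesssim\cN_{2k+1},\qquad k\ge0 .
\end{equation}
Where $|F'|\gtrsim F$, we have $m(\psi)|\partial_v\psi|^2\lesssim|\partial_vf|^2/f$, and \eqref{fisher} applies. It remains to treat the labels near a point $c_i$ in case (I).

Choose $r$ small, and let $0<2d\le|F(c_i\pm r)-F(c_i)|$. Let $\Theta\ge0$ be smooth on $[0,\infty)$, with $\Theta(a)=a$ for $a\le d/2$ and $\Theta(a)=0$ for $a\ge d$. Set $u=\Theta(|f-F(c_i)|)$ where $|\psi-c_i|<r$, and $u=0$ elsewhere. Since $f-F(c_i)$ keeps one sign on this set, $u$ is locally a smooth function of $f$. Moreover,
$$
0\le u\lesssim f,\qquad |\partial_v^2u|\lesssim|\partial_v^2f|+|\partial_vf|^2/f .
$$
By \eqref{root} and \eqref{fisher}, the bounds \eqref{fisher} hold with $u$ in place of $f$. For $\psi$ close to $c_i$, we have $|\partial_v\psi|^2=|\partial_vf|^2/F'(\psi)^2\lesssim|\partial_vu|^2/u$. This proves \eqref{Jk}.

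Finally, let $\ell_k(c)=\oint\langle V\rangle^k|dX|\ge2\pi$. By \eqref{coarea}, $\int m\,\ell_k^2\,dc\le2\pi J_k$. Lemma \ref{lem-geo} and the first bound in \eqref{bath} give
$$
|q_c|\lesssim\ell_0\,e_c^{1/2}+s_c^{1/2}\Big(\oint|\partial_\theta X|^2d\theta\Big)^{1/2},
$$
so that $|Q|\lesssim J_0^{1/2}(P+S)^{1/2}$. The second bound in \eqref{bath} gives instead $\|R_c\|_{L^1}\lesssim\langle c\rangle\ell_k^{1/k}$, and thus $|q_c|\lesssim\langle c\rangle\ell_k^{1+1/k}$. As $m$ decays exponentially, H\"older's inequality yields $|Q|\lesssim J_k^{(k+1)/2k}$ for $k\ge2$. We conclude by \eqref{Jk}.
\end{proof}

\subsection{Estimates on $Q$ from below}

The weight \eqref{weight} is chosen so that Poisson's equation gives a good sign to the last term of \eqref{virial}.

\begin{lemma}\label{lem-lower}
There is an absolute constant $C_0$ such that, if $L$ is large enough,
$$
\int_0^T\big(P+S+\|E\|_{L^2}^2\big)\,dt\le4\big(Q(T)-Q(0)\big)+C_0\delta^2T
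$$
for all $T\ge0$, where $\delta=\iint(1-\chi(\psi_0))f_0+\iint_B(K-f_0)$.
\end{lemma}

\begin{proof}
We multiply \eqref{virial} by $m$ and integrate in $c$. By \eqref{coarea},
$$
Q'=\frac12P+\frac12S-\iint\phi\,m(\psi)\,dxdv .
$$
For $L$ large, $\chi(\psi)=1$ on $B$. Recalling that $\lambda=0$ unless $B$ is a null set, we have almost everywhere
$$
m(\psi)=K\chi(\psi)-(1-\lambda)f+\varrho,\qquad \varrho=(1-\chi(\psi))f+(f-K)1_B .
$$
The function $\varrho$ is transported, so $\|\varrho\|_{L^1}=\delta$. By Poisson's equation, $\iint\phi f=\|E\|_{L^2}^2$. Also, $\|\phi\|_{L^\infty}\le2\|E\|_{L^2}$.

For $L$ large, $m\ge K\chi/2$ on the support of $\chi'$, and thus $\int\chi'^2/m\le16/(KL)$. We use $\iint\phi\,\chi(v)=0$, together with \eqref{cake} and \eqref{bath}, to get
$$
K\Big|\iint\phi\,\chi(\psi)\Big|\le K\|\phi\|_{L^\infty}\int|\chi'|\,\|R_c\|_{L^1}\,dc\le32\Big(\frac KL\Big)^{1/2}\|E\|_{L^2}P^{1/2}.
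$$
Since $\lambda\le1/2$, it follows that
$$
Q'\ge\frac12\big(P+S+\|E\|_{L^2}^2\big)-32\Big(\frac KL\Big)^{1/2}\|E\|_{L^2}P^{1/2}-2\delta\|E\|_{L^2}.
$$
For $L$ large, Young's inequality finishes the proof.
\end{proof}

\subsection{Data without islands}

\begin{proposition}\label{prop-noisland}
Let $f_0$ be layered and satisfy {\rm(I)}. If $\cE(f_0)\ne\cE(F)$ or $\cP(f_0)\ne\cP(F)$, then \eqref{fil} holds for positive times.
\end{proposition}

\begin{proof}
By \eqref{coarea} and the conservation laws, we have at every time
\begin{equation}\label{gap}
\begin{aligned}
\cE(f_0)-\cE(F)&=\frac12\iint(v^2-\psi^2)f+\frac12\|E\|_{L^2}^2,\\
\cP(f_0)-\cP(F)&=\iint(v-\psi)f .
\end{aligned}
\end{equation}
As $m\ge F/2$, we have $\iint(v-\psi)^2f\le2S$. Both right sides are therefore bounded by $CS^{1/2}+\|E\|_{L^2}^2$, with $C$ independent of $t$ and $L$. One of the left sides is not zero. Hence $S+\|E\|_{L^2}^2\ge\kappa$ for some $\kappa>0$ independent of $t$ and $L$.

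Since $B$ is a null set, $\delta\to0$ as $L\to\infty$. Choose $L$ so that $C_0\delta^2\le\kappa/2$. Lemma \ref{lem-lower} then gives \eqref{crit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-large}]
Take $\cO=\RR$, $F=\mu$ and $\gamma_c=\Psi(\cdot,c)$, and let $\psi_0$ be the second component of $\Psi^{-1}$. The loops have bounded length. Each of them meets the line $v=c$, because $\iint R_c=0$. Thus $|V-c|$ is bounded, and so is $q_c$. Condition (I) follows from the assumptions on $\mu$, and Proposition \ref{prop-noisland} applies.

If $\mu$ is even and single-humped, each set $\{\mu>a\}$ is the unique minimizer of $\iint v^2$ among the sets with the same area. Hence $\cE(f_0)>\cE(\mu)$ unless $f_0=\mu$, as in \cite{Gardner}.
\end{proof}

\subsection{Small data: the ridge}\label{sec-ridge}

We turn to Theorem \ref{theo-small}. From now on, $C_\mu$ denotes constants that depend only on $\mu$.

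Let $\omega=-\mu''(0)>0$. We fix $r\in(0,1)$, depending only on $\mu$, so that for $\eps_0$ small
\begin{equation}\label{concave}
|\partial_v^2f_0+\omega|\le\omega/100\qquad\text{for }|v|\le r .
\end{equation}
For $|v|\ge r/2$, the derivative $\partial_vf_0$ has the sign of $\mu'$, and $f_0/C_\mu\le|\partial_vf_0|\le C_\mu$. Thus $f_0(x,\cdot)$ has exactly one critical point $u(x)$. It is a maximum, and $|u|\le C_\mu\eps_0$. We call the graph of $u$ the ridge, and set
$$
h(x)=f_0(x,u(x)),\qquad M=\max h=K,\qquad A=M-\min h\le2\eps_0 .
$$
By the implicit function theorem, $\|u\|_{C^3}\le C_\mu$. Since $h'(x)=\partial_xf^0(x,u(x))$, we get
\begin{equation}\label{h4}
\|h''''\|_{L^\infty}\le C_\mu\eps_0 .
\end{equation}
By \eqref{concave}, $|\partial_vf_0|$ is comparable to $(h-f_0)^{1/2}$ for $|v|\le r$. In particular,
\begin{equation}\label{slope}
|\partial_vf_0|\le C_\mu(M-f_0)^{1/2}\qquad\text{on }\TT\times\RR .
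\end{equation}

Let $B=\{f_0\ge b\}$, with $b=M-2A$. For $0<a<b$, the set $\{f_0=a\}$ consists of two graphs $v_-(x,a)<u(x)<v_+(x,a)$. Their means $c_\pm(a)$ are strictly monotone in $a$, and we take them as labels. Write $v(x,c)$ for the graph with mean $c$, and $F(c)$ for the value of $f_0$ on it. We parametrize this graph by
$$
\theta=\int_0^x\partial_cv(y,c)\,dy .
$$
Then $\theta$ increases by $2\pi$ over one period, $\partial_\theta X=\partial_v\psi_0$, and $|X-\theta|\le2\pi$. The oscillation of the graphs is uniformly bounded. Indeed, where $|v|\ge1$ we have $|\log f_0-\log\mu|\le1$ and $|(\log\mu)'|\ge1/C_\mu$. Finally, $|F'(c)|$ is the harmonic mean of $|\partial_vf_0|$ along the graph.

It follows that $f_0$ is layered. If $A=0$, then $B$ is the ridge and (I) holds, with the mean $\bar u$ of $u$ as the only extremum. If $A>0$, then $b<\min h$ and (II) holds.

\begin{proof}[Proof of Theorem \ref{theo-small} when $A=0$]
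Set $w_\pm=v_\pm-c_\pm$, $p_+=c_+-\bar u$ and $p_-=\bar u-c_-$. The functions $w_\pm$ have mean zero, and $p_\pm>0$. We evaluate \eqref{gap} at $t=0$ by the layer cake formula. This gives
$$
\cE(f_0)-\cE(F)-\bar u\big(\cP(f_0)-\cP(F)\big)=\frac12\|E(0)\|_{L^2}^2+\frac16\int_0^M\!\!\int_\TT W\,dx\,da,
$$
where $W=3p_+w_+^2+3p_-w_-^2+w_+^3-w_-^3$. We claim that
\begin{equation}\label{Wpos}
W\ge p_+w_+^2+p_-w_-^2 .
\end{equation}

Let $\sigma=(2(M-a)/\omega)^{1/2}$, and assume first that $\sigma\le r/4$. By \eqref{concave}, the numbers $v_+-u$, $u-v_-$ and $p_\pm$ all lie in $[0.99\sigma,1.01\sigma]$. Hence $|w_+-w_-|\le0.04\sigma$, and
$$
|w_+^3-w_-^3|\le\frac32|w_+-w_-|(w_+^2+w_-^2)\le0.06\,\sigma\,(w_+^2+w_-^2),
$$
which gives \eqref{Wpos}. If $\sigma\ge r/4$, then $p_\pm\ge r/5\ge\max|u-\bar u|$ for $\eps_0$ small. Since $v_-<u<v_+$, we obtain $w_+\ge-2p_+$ and $w_-\le2p_-$, and \eqref{Wpos} follows again.

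If $f_0$ depends on $x$, the functions $w_\pm$ do not vanish identically. Then $f_0$ and $F$ differ in energy or in momentum, and Proposition \ref{prop-noisland} applies.
\end{proof}

\subsection{Small data: an island}\label{sec-island}

Assume now that $A>0$, so that $f_0$ has contractible level curves. The idea is as follows. Unless $Q$ grows linearly, the field is of size $A^{3/2}$ on average. Such a field is too weak to confine the island around the maximum of $f_0$, which must then wind around the cylinder.

\begin{lemma}\label{lem-field}
If $L$ is large enough, then for all $T\ge0$,
$$
\int_0^T\big(P+\|E\|_{L^\infty}^2\big)\,dt\le C_\mu A^3T+C\big(1+|Q(T)|\big).
$$
\end{lemma}

\begin{proof}
By \eqref{concave}, $|B|\le C_\mu A^{1/2}$. Also $0\le M-f_0\le2A$ on $B$. Hence $\delta\le C_\mu A^{3/2}$ for $L$ large. In view of Lemma \ref{lem-lower}, it suffices to prove that
\begin{equation}\label{Einf}
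\|E\|_{L^\infty}\le C_\mu\big(P^{1/2}+A^{3/2}\big).
\end{equation}
Choose $a_1\in(0,b)$ with $\iint\min(f_0,a_1)\le A^{3/2}$. Let $G=(F-a_1)_+$ on $\cO$, and $G=b-a_1$ elsewhere. We take $L$ so large that $\chi=1$ on the support of $G$. Since $f$ and $\psi$ are transported,
$$
\|f-G(\psi)\|_{L^1}\le2A|B|+A^{3/2}\le C_\mu A^{3/2}.
$$
By \eqref{slope}, $|F'|\le C_\mu(M-F)^{1/2}$, and so
$$
\int_\cO\frac{G'^2}{m}\,dc\le C_\mu\int_\cO\frac{|F'|\,dc}{(M-F)^{1/2}}\le2C_\mu\int_0^M\frac{da}{(M-a)^{1/2}}\le C_\mu .
$$
Now \eqref{cake} and \eqref{bath} give $\|G(\psi)-G(v)\|_{L^1}\le C_\mu P^{1/2}$. Finally, we have $\|E\|_{L^\infty}\le\|\rho-\bar\rho\|_{L^1}\le2\|f-G(v)\|_{L^1}$, and \eqref{Einf} follows.
\end{proof}

Let $h(x_0)=M$. For $M-A<a<M$, let $I_a\subset\RR$ be the component of $\{h>a\}$ that contains $x_0$, and set
$$
D_a=\{(x,v)\in\RR^2:\ x\in I_a,\ f_0(x,v)>a\}.
$$
This is a bounded, simply connected open set. It is disjoint from its translates by $(2\pi j,0)$, $j\neq0$, and $f_0=a$ on its boundary. Let $D=D_{M-A/2}$, and let $\Sigma$ be its area.

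By \eqref{h4} and the Landau-Kolmogorov inequality, $\|h''\|_{L^\infty}\le C_\mu(A\eps_0)^{1/2}$. Therefore $h\ge M-A/4$ on an interval around $x_0$ of length $(A/\eps_0)^{1/4}/C_\mu$. Over this interval, the height of $D$ is at least $A^{1/2}/C_\mu$. Thus
\begin{equation}\label{Sigma}
\Sigma^4\ge\frac{A^3}{C_\mu\eps_0}.
\end{equation}
This is where four derivatives are used.

Write $\Phi_t(p)=(X_p(t),V_p(t))$. For $p,p'\in D$, let $n_T(p,p')$ be the number of times $t\in(0,T]$ at which $X_p(t)-X_{p'}(t)\in2\pi\ZZ\setminus\{0\}$.

\begin{lemma}\label{lem-cross}
For all $T\ge0$, $\ \int_D\int_Dn_T\,dp\,dp'\lesssim1+\|\partial_vf(T)\|_{L^2}$.
\end{lemma}

\begin{proof}
Fix $p'\in D$, a level $a\in(M-A,M-A/2)$, and an integer $j\ne0$. The vector
$$
z(t,p)=\Phi_t(p)-\Phi_t(p')-(2\pi j,0)
$$
does not vanish on the simply connected set $[0,T]\times D_a$. We may thus write $z=|z|(\sin\alpha,\cos\alpha)$ with $\alpha(t,p)$ continuous. The value $\alpha(t,p')$ does not depend on $t$.

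We have $X_p-X_{p'}=2\pi j$ exactly when $\alpha\in\pi\ZZ$. At such a time $\partial_t\alpha=1$, because $\partial_tz_1=z_2$. The number of these times in $(0,T]$ is therefore
$$
\lfloor\alpha(T,p)/\pi\rfloor-\lfloor\alpha(0,p)/\pi\rfloor .
$$
Since $D_a$ is connected, this is at most $k_j(T)+k_j(0)$, where $k_j(t)$ is the number of multiples of $\pi$ attained by $\alpha(t,\cdot)$ on $D_a$.

The set $\Phi_t(D_a)\cap\{x=X_{p'}(t)+2\pi j\}$ is a union of open vertical segments, and the angle is constant on each of them. Hence there are at least $k_j(t)$ segments. As $j$ varies, all these segments project to disjoint segments of a single vertical line in $\TT\times\RR$, and $f(t)=a$ at their lower endpoints. It follows that
$$
n_T(p,p')\le\sum_{t\in\{0,T\}}\#\big\{v:\ f(t,X_{p'}(t),v)=a\big\}.
$$
We average over $a$. By the area formula,
$$
n_T(p,p')\le\frac2A\sum_{t\in\{0,T\}}\int\big(|\partial_vf|\,1_{\{f\ge b\}}\big)(t,X_{p'}(t),v)\,dv .
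$$

The term with $t=0$ is bounded. For the other one, let $\beta(x)$ be the measure of $\{v:f(T,x,v)\ge b\}$. Since $\Phi_T(D)$ embeds in $\{f(T)\ge b\}$, the integral of this term over $p'\in D$ is at most $2/A$ times
$$
\int_\TT\beta^{3/2}\,\|\partial_vf(T,x,\cdot)\|_{L^2_v}\,dx\le\|\beta\|_{L^3}^{3/2}\,\|\partial_vf(T)\|_{L^2}.
$$
Finally, $\beta^3\le12\,b^{-1}\int v^2f(T)\,dv$, so $\|\beta\|_{L^3}\lesssim1$ by the conservation of energy.
\end{proof}

\begin{lemma}\label{lem-wind}
There is an absolute constant $C_1$ such that, for all $T\ge0$,
$$
C_1^{-1}\Sigma^4T\le\int_0^T\|E\|_{L^\infty}^2\,dt+C\Big(1+\int_D\int_Dn_T\,dp\,dp'\Big).
$$
\end{lemma}

\begin{proof}
Set $\kappa=\Sigma/(32\pi)$ and $\tau=3\pi/\kappa$, and consider the $\lfloor T/\tau\rfloor$ windows $[i\tau,(i+1)\tau]$ contained in $[0,T]$. We call a window quiet if the integral of $\|E\|_{L^\infty}$ over it is at most $\kappa$. On any other window, the integral of $\|E\|_{L^\infty}^2$ is at least $\kappa^2/\tau=C_1^{-1}\Sigma^4\tau$, which defines $C_1$.

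Consider a quiet window, and fix $p'\in D$. At the start of the window, the points $p\in D$ with $|V_p-V_{p'}|<4\kappa$ have area at most $16\pi\kappa=\Sigma/2$, because $D$ embeds in the cylinder. For the other points, $|V_p-V_{p'}|\ge2\kappa$ throughout the window. Then $X_p-X_{p'}$ moves monotonically by at least $6\pi$. It passes through at least two points of $2\pi\ZZ$ in the open window, and one of them is not zero. Each quiet window thus contributes at least $\Sigma^2/2$ to $\iint n_T$. Summing over the windows proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-small} when $A>0$]
We add the estimates of Lemmas \ref{lem-field} and \ref{lem-wind}, and use Lemma \ref{lem-cross}. This gives
$$
\big(C_1^{-1}\Sigma^4-C_\mu A^3\big)T+\int_0^TP\,dt\lesssim1+|Q(T)|+\|\partial_vf(T)\|_{L^2}.
$$
By \eqref{Sigma}, the coefficient of $T$ is positive if $\eps_0$ is small, depending only on $\mu$. Hence \eqref{crit} holds, and Proposition \ref{prop-crit} completes the proof.
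\end{proof}

\end{document}
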